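\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\holim}{\operatornamewithlimits{holim}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\st}{st}
\newcommand{\LL}{\mathbb{L}^{-\infty}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ff}{\mathfrak{f}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\begin{document}
\title[Asymptotic Contractions and the Assembly Map]{Asymptotic Contractions and the Algebraic $L$-theory Assembly Map}
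\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The assembly maps in algebraic $L$- and $K$-theory for the family of finite subgroups are shown to be split injective, with arbitrary coefficients, for a large class of groups. The class contains the groups whose universal proper space has a suitable compactification, all linear groups over commutative rings, and all elementary amenable groups. It is closed under amalgamated products and, more generally, under actions on CAT(0) complexes. No lower $K$-groups are required to vanish, and the universal proper space may be infinite dimensional.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group, $\ff$ its family of finite subgroups, and $E\Gamma(\ff)$ the universal space for that family. For an additive category $\cA$ with involution and $\Gamma$-action there is an assembly map
\begin{equation}\label{assembly}
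H_*^{\Gamma}(E\Gamma(\ff);\LL_{\cA})\longrightarrow L_*^{\langle-\infty\rangle}(\cA[\Gamma]),
\end{equation}
and there is a similar map in nonconnective $K$-theory. When $\cA$ is given by a ring $R$, the target is $L_*^{\langle-\infty\rangle}(R\Gamma)$. The injectivity of these maps is the integral Novikov conjecture, in the form appropriate to groups with torsion.

Call $\Gamma$ \emph{compactifiable} if some model $\cE$ for $E\Gamma(\ff)$ is a finite $\Gamma$-CW complex and is an open invariant subset of a compact Hausdorff $\Gamma$-space $X$ with two properties:
\begin{itemize}
\item the fixed set in $X$ of each finite subgroup is contractible;
\item given a compact set $K\subset\cE$ and a neighborhood $U$ of a point $\xi\in X-\cE$, some neighborhood of $\xi$ meets only those translates $gK$ that lie in $U$.
\end{itemize}
Extending work of Carlsson and Pedersen~\cite{cp}, Rosenthal~\cite{ros} split the map~\eqref{assembly} for such a group and a ring $R$ under three further assumptions: $X$ is metrizable, $\cE^H$ is dense in $X^H$ for $H\in\ff$, and $K_{-i}(RH)=0$ for $H\in\ff$ and large $i$.

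Later work replaced the compactification by finite asymptotic dimension~\cite{bro} and then by forms of finite decomposition complexity~\cite{rty,kasfdc,bekw}. In this way Kasprowski~\cite{kaslie,kaslin} reached those finitely generated linear groups, and subgroups of Lie groups, that have a finite dimensional $E\Gamma(\ff)$. All of these theorems for~\eqref{assembly} need a finite dimensional $E\Gamma(\ff)$, and their $L$-theory versions need lower $K$-groups to vanish. The theorem below needs neither.

Throughout, a \emph{CAT(0) complex} is a piecewise Euclidean CAT(0) polyhedral complex with finitely many isometry types of cells, and groups act on it by cellular isometries. The complex need not be locally finite, and the action need not be proper or cocompact.

\begin{theoremA}
There is a class of groups $\fS$ such that, for $\Gamma\in\fS$ and every $\cA$, the map~\eqref{assembly} has a left inverse that is natural in $\cA$, and such that the following hold.
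\begin{enumerate}
\item Every compactifiable group is in $\fS$.
\item A group that acts on a CAT(0) complex with all cell stabilizers in $\fS$ is in $\fS$.
\item $\fS$ is closed under subgroups and directed unions. If $q:Q\to Q'$ is a homomorphism, $Q'\in\fS$, and $q^{-1}(K)\in\fS$ for all finite $K\le Q'$, then $Q\in\fS$.
\item $\fS$ contains every group that satisfies the Farrell--Jones conjecture with coefficients.
\item $\fS$ contains every elementary amenable group, every subgroup of $GL_n(A)$ for any commutative ring $A$, and every subgroup of a Lie group with finitely many components.
\end{enumerate}
The same statement holds in $K$-theory.
\end{theoremA}

Part (1) is the theorem of~\cite{ros} with its three extra assumptions removed and with general coefficients. By (2), the class is closed under amalgamated products and HNN extensions. Part (5) covers groups such as $SL_3(\mathbb{Z}[t])$ and the discrete group $GL_n(\mathbb{C})$, which have no finite dimensional $E\Gamma(\ff)$. The Farrell--Jones conjecture is known for virtually solvable groups~\cite{wegner} and for $GL_n(\mathbb{Q})$~\cite{rueping}, but to our knowledge it is open for general linear groups and for general elementary amenable groups. The operator algebra counterpart of (5) for linear groups is due to Guentner, Higson and Weinberger~\cite{ghw}.

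Two further splitting theorems come out of the proof. Both also hold in $K$-theory.

\begin{theoremB}
If $\Gamma$ is any group acting on a CAT(0) complex $E$, then the map $H_*^{\Gamma}(E;\LL_{\cA})\to L_*^{\langle-\infty\rangle}(\cA[\Gamma])$ is split injective for every $\cA$.
\end{theoremB}

\begin{theoremC}
Let $\Gamma$ be any group and $\mathcal{F}\supseteq\ff$ a family of subgroups that belong to $\fS$, for example the virtually cyclic subgroups. Then the map $H_*^{\Gamma}(E\Gamma(\ff);\LL_{\cA})\to H_*^{\Gamma}(E\Gamma(\mathcal{F});\LL_{\cA})$ is split injective for every $\cA$.
\end{theoremC}

For trees, Theorem~B goes back to the splitting theorems of Waldhausen~\cite{wald} and Cappell~\cite{cappell}. For the virtually cyclic family, Theorem~C is known in $K$-theory~\cite{bartels,ls,bekw}, and its $L$-theory version is stated in~\cite{bartels} under a vanishing assumption on lower $K$-groups.

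One would like to split~\eqref{assembly} for every group, and that is not achieved here. Each step of our argument uses a finite dimensional complex, so it does not treat Thompson's groups or general amenable groups. Nor do we claim that $\fS$ contains all the groups covered by~\cite{bro,kasfdc,bekw}.

\subsection{Outline of the Argument}

In~\cite{cp,ros} the splitting is obtained from homotopy fixed sets. This brings in infinite products of categories, and with them the condition on lower $K$-theory. We use instead a finite homotopy limit, indexed by the types of simplices of a complex $E$. The geometric input is an \emph{asymptotic contraction} of $E$, which plays the role of a vector field that points toward a base point and is almost invariant. The model is Kasparov's dual Dirac element~\cite{kasparov}, its version for buildings~\cite{ks}, and the Lipschitz classes of Connes, Gromov and Moscovici~\cite{cgm}.

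An asymptotic contraction gives more than a splitting. With both sides regarded as functors of $\cA$, it shows that there are no nontrivial maps from the cofiber of the assembly map to its source. This is analogous to the description of dual Dirac elements by Meyer and Nest~\cite{mn}. Unlike split injectivity, this property passes from stabilizers to the whole group.

Section~\ref{prelim} sets up the formal arguments and the controlled categories. The central result, Theorem~\ref{key}, is proved in Section~\ref{contractions}. Asymptotic contractions are constructed from compactifications in Section~\ref{compact} and from nonpositive curvature in Section~\ref{cat}. Sections~\ref{proof} and~\ref{linear} deduce the theorems above.

\section{Preliminaries}\label{prelim}

\subsection{Coefficients and the Functor $\LL$}

A \emph{coefficient category} for $\Gamma$ is a small category enriched in abelian groups, with a strict involution and a strict left $\Gamma$-action commuting with it. These form an ordinary category $\mathfrak{C}_\Gamma$, whose morphisms are the additive functors that strictly preserve both structures. Direct sums are not required. By $\LL(\cA)$ we mean the value of $\LL$ on the additive category of finite families of objects of $\cA$. We use the following properties; see~\cite[Sections 1 and 4]{cp} and~\cite[Theorem 5.1]{bl}.

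\begin{enumerate}
\item[(L1)] A fully faithful functor that is surjective up to unitary isomorphism induces an equivalence.
\item[(L2)] If there is an endofunctor $S$ of $\cA$ and a natural unitary isomorphism $\mathrm{id}\oplus S\cong S$ (a \emph{swindle}), then $\LL(\cA)\simeq0$.
\item[(L3)] A Karoubi filtration $\mathcal{V}\subset\mathcal{U}$ that is compatible with the involution gives a cofiber sequence $\LL(\mathcal{V})\to\LL(\mathcal{U})\to\LL(\mathcal{U}/\mathcal{V})$.
\item[(L4)] $\LL$ commutes with finite products and directed unions.
\end{enumerate}

Nonconnective $K$-theory has the same properties, and the results on the Farrell--Jones conjecture quoted in Sections~\ref{proof} and~\ref{linear} hold in both theories. The proofs in $K$-theory are therefore obtained by deleting every mention of involutions.

\subsection{The Assembly Map as a Natural Transformation}

For a $\Gamma$-set $T$, the category $\cA*_\Gamma T$ has objects $(A,s)$ with $A\in\cA$ and $s\in T$. Its morphisms from $(A,s)$ to $(A',s')$ form the group $\bigoplus_{gs=s'}\operatorname{Hom}(gA,A')$. Put $\cA[\Gamma]=\cA*_\Gamma\bullet$, so that $\cA*_\Gamma\Gamma/H$ is equivalent to $\cA[H]$. The functor $T\mapsto\LL(\cA*_\Gamma T)$ extends, by homotopy colimits, to $\Gamma$-CW complexes $Y$~\cite{dl,br}. We call the resulting spectrum $M^\Gamma_Y(\cA)$. Its homotopy groups are $H^\Gamma_*(Y;\LL_\cA)$, and the assembly map is induced by $Y\to\bullet$. For rings this is the map studied in~\cite{ros}, by~\cite{hp}.

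We regard $M_Y=M_Y^\Gamma$ as an object of the stable $\infty$-category of all functors from $\mathfrak{C}_\Gamma$ to spectra, formed in a larger universe. Mapping spectra in this category are denoted by $\map$. Let $N_Y=N^\Gamma_Y$ be the cofiber of $M_Y\to M_\bullet$. For $\Gamma$-CW complexes $Y$ and $W$, write
\[ Y\perp_\Gamma W\quad\text{if}\quad\map(N_Y,M_W)\simeq0. \]

For $H\le\Gamma$, the restriction functor $\res:\mathfrak{C}_\Gamma\to\mathfrak{C}_H$ has a left adjoint $\ind$. The category $\ind\mathcal{B}$ consists of copies of $\mathcal{B}$ indexed by $\Gamma/H$, with only zero morphisms between different copies. There are natural equivalences
\begin{equation}\label{shapiro}
M^\Gamma_{\Gamma\times_HY}\simeq M^H_Y\circ\res,\qquad M^\Gamma_W\circ\ind\simeq M^H_W .
\end{equation}
It is enough to see this for discrete $Y$ and $W$. There the inclusions $\cA*_HY\to\cA*_\Gamma(\Gamma\times_HY)$ and $\mathcal{B}*_HW\to(\ind\mathcal{B})*_\Gamma W$ satisfy (L1).

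\begin{lem}\label{formal}
Let $Y$, $Y'$ and $W$ be $\Gamma$-CW complexes.
\begin{enumerate}
\item[(i)] If $Y\perp_\Gamma Y$, then $M_Y\to M_\bullet$ has a left inverse.
\item[(ii)] Suppose that $Y\perp_HW$ for every isotropy group $H$ of $Y'$, and let $C$ be the cofiber of $M_{Y\times Y'}\to M_{Y'}$. Then $\map(C,M_W)\simeq0$. If also $Y'\perp_\Gamma W$, then $Y\times Y'\perp_\Gamma W$.
\item[(iii)] If $\Gamma$ is a directed union of subgroups $\Gamma_i$ with $Y\perp_{\Gamma_i}W$, then $Y\perp_\Gamma W$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the map $\map(M_\bullet,M_Y)\to\map(M_Y,M_Y)$ is an equivalence, so the identity lifts.

Since $\ind$ is left adjoint to $\res$, precomposition with $\res$ is left adjoint to precomposition with $\ind$. Together with~\eqref{shapiro} this gives
\begin{equation}\label{adj}
\map(N^H_Y\circ\res,M^\Gamma_W)\simeq\map(N^H_Y,M^\Gamma_W\circ\ind)\simeq\map(N^H_Y,M^H_W).
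\end{equation}
In (ii), the functor $C$ is built by colimits from its values at the orbits $\Gamma/H$ in $Y'$, and these values are $N^H_Y\circ\res$. So~\eqref{adj} gives the first claim. The second follows from the cofiber sequence $C\to N_{Y\times Y'}\to N_{Y'}$.

In (iii), we have $\cA*_\Gamma T=\bigcup_i\cA*_{\Gamma_i}T$ for every $\Gamma$-set $T$. Hence $N^\Gamma_Y\simeq\colim_iN^{\Gamma_i}_Y\circ\res$ by (L4), and~\eqref{adj} applies again.
\end{proof}

\subsection{Continuously Controlled Algebra}

The categories below are variants of those in~\cite{cp,bfjr}. We need one version with compact supports and one without, so we include the proofs. A nonnegative function on a set \emph{tends to $0$} if, for each $\varepsilon>0$, it is less than $\varepsilon$ outside a finite subset.

Let $\Gamma$ act isometrically on a metric space $Z$. An object of $\cO(Z)$ is a family $(A_i,z_i,t_i)_{i}$, together with an element $\gamma\in\Gamma$ called its \emph{origin}. Here $A_i\in\cA$, the \emph{label} $z_i$ is a point of $Z$, and $t_i$ is a positive integer, each integer occurring only finitely often. Indices are drawn from one fixed, sufficiently large set closed under forming pairs. A morphism to $(A'_j,z'_j,t'_j)_j$ is a matrix of morphisms $\phi_{ji}:A_i\to A'_j$ that is \emph{controlled}: on the support of the matrix, $|t_i-t'_j|$ is bounded and $d(z_i,z'_j)$ tends to $0$. Origins impose no condition on morphisms. Their only purpose is to make a later construction strictly equivariant. The involution is the conjugate transpose, and $\Gamma$ acts on the $A_i$, the $z_i$ and the origin.

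Let $B\subset Z$ be closed and invariant, and put $\delta(z)=\min\{1,d(z,B)\}$, with $\delta=1$ if $B$ is empty. The pointed space $Z/B=(Z-B)\cup\{*\}$ has the metric
\[ \min\{d(z,z'),\ \delta(z)+\delta(z')\}, \]
the distance from $z$ to $*$ being $\delta(z)$. The objects for which $\delta(z_i)$ tends to $0$ form a full subcategory $\cO(Z)_B$. Decomposing families into subfamilies makes it a Karoubi filtration. A matrix vanishes in the quotient exactly when $\delta(z_i)$ tends to $0$ on its support, and we then call it \emph{negligible}. Let $\cD(Z,B)$ be the full subcategory of the quotient on the objects with no label in $B$. It is equivalent to the quotient.

Suppose a matrix is controlled only for the metric of $Z/B$. The entries at which the minimum above is not attained by $d$ form a negligible matrix, and what remains is controlled in $Z$. Thus $\cD(Z,B)$ depends only on the pointed metric space $Z/B$, and we also write it as $\cD(Z/B)$. It is strictly functorial for uniformly continuous pointed $\Gamma$-maps. Such a map changes the labels and deletes the summands sent to $*$.

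A \emph{colored complex} is a simplicial $\Gamma$-complex $E$ whose vertices are colored invariantly by a finite set $\{0,\dots,m\}$, so that the vertices of each simplex have distinct colors. The barycentric subdivision of any finite dimensional complex is an example. The \emph{type} of a simplex is its set of colors. We give $E$ the $\ell^1$-metric $d$ in barycentric coordinates, and products the maximum metric. Continuity of maps between complexes refers to the CW topology. Write $I=[0,1]$ and $\II^k=(I^k,\partial I^k)$.

Let $B\subset Z$ be invariant subcomplexes of the product of a colored complex with a compact polyhedron on which $\Gamma$ acts trivially. Define $\cD_c(Z,B)\subset\cD(Z,B)$ to be the full subcategory of objects whose labels lie in a finite subcomplex. It is functorial for all continuous $\Gamma$-maps of pairs.

Call a functor $F$ from $\mathfrak{C}_\Gamma$ to spectra \emph{cellular} if it can be obtained from the functors $M_{\Gamma/H}$ by colimits and shifts. The $M_Y$ and $N_Y$ are cellular. The categories $\cD$ and $\cD_c$ are strictly functorial in $\cA$, so we can define new functors on $\mathfrak{C}_\Gamma$ by
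\[ F[Z,B]=F\circ\cD(Z,B),\qquad F_c[Z,B]=F\circ\cD_c(Z,B). \]
We omit $B$ when it is empty.

\begin{prop}\label{homology}
Let $F$ be cellular.
\begin{enumerate}
\item[(i)] For $B'\subset B\subset Z$, the sequence $F_c[B,B']\to F_c[Z,B']\to F_c[Z,B]$ is a cofiber sequence.
\item[(ii)] $F_c$ is invariant under $\Gamma$-homotopy. If $F=M_{\Gamma/H}$, it is defined on $H$-maps and invariant under $H$-homotopy.
\item[(iii)] Naturally in $F$, we have $F_c[(Z,B)\times\II^k]\simeq\Sigma^kF_c[Z,B]$, and $F_c[T](\cA)\simeq\Sigma F(\coprod_T\cA)$ for a $\Gamma$-set $T$.
\item[(iv)] If $E$ is a colored complex and $B$ is an invariant subcomplex, then the map $F_c[(E,B)\times\II^k]\to F[(E,B)\times\II^k]$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Each assertion says that certain maps, natural in $F$, are equivalences. So we may assume that $F(\cA)=\LL(\cA[H])$. Passing from $\cA$ to $\cA[H]$ preserves $H$-equivariant equivalences, swindles, Karoubi filtrations and their quotients. We prove (i) and (iii) both with and without the subscript $c$.

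For (i) it suffices to treat $B'=\emptyset\neq B$. Moving labels to nearby points of $B$ shows that $\cO(B)\to\cO(Z)_B$ is an equivalence. The subcategories of finite families in $\cO(B)$ and $\cO(Z)$ are equivalent as well. Now apply (L3) to the three Karoubi filtrations involved.

Next consider $\cD(Z\times I,\ Z\times0\cup B\times I)$. Let $S$ replace a summand $(A_i,(z_i,u_i),t_i)$ by the summands
\[ (A_i,(z_i,u_i-n/t_i),t_i),\qquad 0\le n<u_it_i. \]
For a morphism $\phi$, put $\phi_{ji}$ between the summands $(i,n)$ and $(j,n)$ whenever both exist. This is controlled, since $|n/t_i-n/t'_j|\le|t_i-t'_j|/t'_j$. If only one of the two summands exists, its label is close to $Z\times0$, so $S$ preserves composition up to negligible matrices. Shifting $n$ by one moves labels by $1/t_i$ and gives $S\cong\mathrm{id}\oplus S$. Hence $F$ vanishes on this category, and likewise on its compactly supported version. With (i), this proves (ii) and the first part of (iii).

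For a $\Gamma$-set $T$, consider the subcategory of $\cO(T)$ whose matrices connect only summands with equal labels. It has a swindle, the sum of all the shifts $t\mapsto t+n$ with $n\ge0$. Its finite families are equivalent to the finite families in $\coprod_T\cA$, and the quotient by them is $\cD(T)$. The same is true with compact supports, and the finite families are the same. This completes (iii) and shows that $F_c[T]\simeq F[T]$.

For (iv), filter $E$ by its finitely many skeleta. Stabilizers fix simplices pointwise. So the $n$-th subquotient of $E/B$ is equivariantly and uniformly isomorphic to the quotient space of the pair $T\times\II^n$, where $T$ is the set of $n$-simplices not in $B$. By (i) and (iii), we are reduced to the case of $T$.
\end{proof}

\subsection{Stable Maps out of Contractible Spaces}

The next lemma takes the place of Steenrod homology and the Conner conjecture in~\cite{ros}.

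\begin{lem}\label{acyclic}
Let $H$ be a finite group, and let $X$ be a compact Hausdorff $H$-space with $X^K$ contractible for all $K\le H$. For a finite pointed $H$-complex $Z$, the inclusion of the constant maps
\[ \{\Map^H(\bullet,\Sigma^kZ)\}_k\longrightarrow\{\Map^H(X,\Sigma^kZ)\}_k \]
is a stable equivalence of spectra.
\end{lem}

\begin{proof}
For a locally compact Hausdorff $H$-space $U$, let $h^H(U;Z)$ be the spectrum whose $k$-th space consists of the pointed $H$-maps from the one point compactification $U^+$ to $\Sigma^kZ$. We omit $H$ when it is trivial. The spaces $\Sigma^kZ$ are equivariant Euclidean neighborhood retracts. Therefore a closed invariant subset $A$ gives a fiber sequence
\[ h^H(U-A;Z)\to h^H(U;Z)\to h^H(A;Z), \]
and there are Mayer--Vietoris sequences for open and for closed covers. Also, $h^H$ takes directed unions of open sets to colimits. Indeed, deforming a neighborhood of the base point of $\Sigma^kZ$ into the base point gives any compact family of maps a common compact support.

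Suppose that a finite group $Q$ acts freely on $U$, and let $Z'$ be a finite pointed $Q$-complex. There are natural maps
\[ h^Q(U;Z')\longrightarrow h(U;Z')^{hQ}\longleftarrow h(U;Z')_{hQ}, \]
the second being the norm. Both are equivalences when $U=Q\times U_0$. By Mayer--Vietoris they are equivalences when $U$ is a finite union of open sets of that form. Taking the colimit over such finite unions gives $h^Q(U;Z')\simeq h(U;Z')_{hQ}$ for all free $U$.

Now let $U=CX-X$, where $CX$ is the cone. As $CX$ is $H$-contractible, we must show that $h^H(U;Z)\simeq0$. Since $X^K$ is contractible, $h(U^K;Z')\simeq0$ for every $K\le H$ and every $Z'$. Intersections of fixed sets are fixed sets, so the same vanishing holds for unions of the $U^K$. It therefore holds for $U_K=U^K-\bigcup_{K'>K}U^{K'}$. The group $Q=N_H(K)/K$ acts freely on $U_K$, and so
\[ h^H(H\cdot U_K;Z)=h^Q(U_K;Z^K)\simeq h(U_K;Z^K)_{hQ}\simeq0. \]
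Filtering $U$ by orbit types finishes the proof.
\end{proof}

\section{The Main Theorem}

\subsection{Asymptotic Contractions}\label{contractions}

Let $E$ be a colored complex with colors $\{0,\dots,m\}$, and let $k\ge0$. For a simplex $\sigma$ with open star $\st(\sigma)$, let $Z_\sigma$ be the quotient of $E\times I^k$ by the complement of $\st(\sigma)\times(0,1)^k$. Write $[x,w]$ for the class of $(x,w)$. For $\sigma\subset\tau$ there is a collapse map $Z_\sigma\to Z_\tau$.

For $J\subseteq\{0,\dots,m\}$, let $B_J$ be the subcomplex of simplices whose type does not contain $J$. Let $Z_J$ be the quotient space of the pair $(E,B_J)\times\II^k$. If $\sigma$ has type $J$ and $x\in\st(\sigma)$, then the distances from $x$ to $B_J$ and to $E-\st(\sigma)$, truncated at $1$, both equal $\min\{1,2\min_{v\in\sigma}x_v\}$. So for $J\ne\emptyset$ the space $Z_J$ is the wedge of the $Z_\sigma$ with $\sigma$ of type $J$. Each wedge summand is embedded isometrically, and points of different summands are close only if both are close to $*$.

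The coloring identifies a simplex $\sigma$ of type $J$ with the face $\Delta^J$ of the standard $m$-simplex. Write $y^\sigma\in\sigma$ for the point corresponding to $y\in\Delta^J$. Put
\[ P_J=E\times I\times\Delta^J\times I^k, \]
with $\Gamma$ acting on the first factor, and denote its points by $p=(x,u,y,w)$.

\begin{defi}
An \emph{asymptotic contraction} of $E$ consists of an integer $k\ge0$, a $\Gamma$-map $\kappa:E\to E$ that is $\Gamma$-homotopic to the identity, and functions $f^t_\sigma:P_J\to Z_\sigma$. There is one function for each positive integer $t$ and each simplex $\sigma$, where $J$ is the type of $\sigma$. They need not be continuous, but must satisfy the following.
\begin{enumerate}
\item[(C1)] $f^t_\sigma(p)=*$ if $w\in\partial I^k$. If $\sigma\subset\tau$ and $p\in P_J$, then $f^t_\tau(p)$ is the image of $f^t_\sigma(p)$ under the collapse.
\item[(C2)] $f^t_\sigma(p)=[\kappa x,w]$ if $u=0$, and $f^t_\sigma(p)$ is independent of $x$ if $u=1$.
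\item[(C3)] For fixed $t$, $J$ and $p$, only finitely many $\sigma$ of type $J$ have $f^t_\sigma(p)\ne*$.
\item[(C4)] Let $g\in\Gamma$. Let $p_n$ and $p'_n$ be sequences in a finite subcomplex of $P_J$ with $d(p_n,p'_n)\to0$, and let $t_n\to\infty$ with $|t_n-t'_n|$ bounded. Then
\[ \sup_{\sigma\text{ of type }J}d\big(f^{t'_n}_{g\sigma}(gp'_n),\ gf^{t_n}_\sigma(p_n)\big)\longrightarrow0. \]
\end{enumerate}
\end{defi}

It is enough for (C2) to hold up to an error that tends to $0$ as $t\to\infty$, uniformly in $\sigma,y,w$ and in $x$ ranging over any finite subcomplex. One can then redefine $f$ at $u=0$ to be $[\kappa x,w]$, and at $u=1$ to be its value at a fixed point $x_0$. This does not affect the other conditions.

\begin{theo}\label{key}
Let $E$ be a colored complex that has an asymptotic contraction and all of whose fixed sets are empty or contractible. Then $E\perp_\Gamma W$ for every $\Gamma$-CW complex $W$ each of whose isotropy groups fixes a point of $E$.
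\end{theo}

\begin{proof}
For a cellular functor $F$, put
\[ h(F)=\holim_{\emptyset\ne J\subseteq\{0,\dots,m\}}F[Z_J]. \]
This is a finite limit, and the structure maps are induced by the collapses.

\smallskip
\emph{Step 1. The canonical map $F_c[E\times\II^k]\to h(F)$ is an equivalence.}
By Proposition~\ref{homology}(iv), it suffices to show that the cube $J\mapsto F_c[(E,B_J)\times\II^k]$ is cartesian, where now $J=\emptyset$ is allowed. Filter $E$ by skeleta. Each subquotient is a sum of cubes, one for each type $J'$. The cube belonging to $J'$ is constant on the subsets $J\subseteq J'$ and zero elsewhere. All of its maps in a direction $j\in J'$ are equivalences, so it is cartesian.

\smallskip
\emph{Step 2. The contraction defines functors}
\[ \Phi_J:\cD_c(E\times I\times\Delta^J\times\II^k)\longrightarrow\cD(Z_J). \]
Given an object $(A_i,p_i,t_i)_i$ with origin $\gamma$, and $\sigma$ of type $J$, put
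\[ z_{i\sigma}=\gamma\,f^{t_i}_{\gamma^{-1}\sigma}(\gamma^{-1}p_i)\in Z_\sigma. \]
The image object has origin $\gamma$, and it has a summand $(A_i,z_{i\sigma},t_i)$ for each pair $(i,\sigma)$ with $z_{i\sigma}\ne*$. This is an object by (C3). As the index of that summand we use $(i,\gamma^{-1}z_{i\sigma})$, where $\gamma^{-1}z_{i\sigma}$ is viewed as a point of $E\times I^k$.

Let $\phi$ be a morphism to $(A'_j,p'_j,t'_j)_j$, with origin $\gamma'$. Define $\Phi_J(\phi)$ by placing $\phi_{ji}$ between the summands $(i,\sigma)$ and $(j,\sigma)$ whenever both exist. Condition (C4), with $g=\gamma'^{-1}\gamma$, shows that
\begin{equation}\label{control}
\sup_\sigma d(z_{i\sigma},z'_{j\sigma})\ \text{ tends to $0$ on the support of $\phi$.}
\end{equation}
Each pair $(i,j)$ contributes finitely many entries, so $\Phi_J(\phi)$ is controlled. The difference between $\Phi_J(\psi\phi)$ and $\Phi_J(\psi)\Phi_J(\phi)$ comes from composites through pairs $(j,\sigma)$ with $z'_{j\sigma}=*$. It is negligible by~\eqref{control}. By (C1) and (C4), negligible matrices go to negligible matrices. Thus $\Phi_J$ is a functor. It strictly preserves the involution and the $\Gamma$-action, and it is strictly natural in $\cA$.

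For $J\subset J'$, the functors $\Phi_J$ and $\Phi_{J'}$ commute strictly with the inclusion $\Delta^J\subset\Delta^{J'}$ and the collapse $Z_J\to Z_{J'}$. On objects this follows from (C1) and the choice of indices. On morphisms, the two composites differ only in entries that join different wedge summands of $Z_{J'}$. The labels of those entries are asymptotically close, so the entries form a negligible matrix.

\smallskip
\emph{Step 3. There is a map $r_F:F_c[\II^k]\to h(F)$, natural in $F$, whose composite with the projection $\pi:F_c[E\times\II^k]\to F_c[\II^k]$ is an equivalence.}
Projecting away $\Delta^J$ induces an equivalence on $F_c$, and the poset of nonempty sets $J$ is contractible. Hence the $\Phi_J$ induce a map
\[ \Theta:F_c[E\times I\times\II^k]\longrightarrow h(F). \]
Its restrictions $\Theta_0$ and $\Theta_1$ to $u=0$ and $u=1$ are homotopic, by Proposition~\ref{homology}(ii).

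At $u=0$, condition (C2) gives $z_{i\sigma}=[\kappa x_i,w_i]$. So $\Phi_J$ is the functor induced by $(x,y,w)\mapsto[\kappa x,w]$, followed by the reindexing $i\mapsto(i,\gamma^{-1}z_i)$. As in Step~2, the entries joining different wedge summands are negligible. Reindexing is a self-equivalence of $\cD(Z_J)$ that commutes with the collapses. Since $\kappa$ is $\Gamma$-homotopic to the identity, Step~1 shows that $\Theta_0$ is an equivalence.

At $u=1$, the formula for $\Phi_J$ does not involve the $x_i$. It therefore defines compatible functors on the categories $\cD_c(\Delta^J\times\II^k)$, and $\Phi_J$ factors through them. These functors induce $r_F$, and $r_F\pi\simeq\Theta_1\simeq\Theta_0$.

\smallskip
\emph{Step 4. Conclusion.}
If a subgroup $H$ fixes a point of $E$, then $E$ is $H$-contractible, by the equivariant Whitehead theorem. Take $F=N_E$. For an isotropy group $H$ of $E$, the equivalence~\eqref{shapiro} gives
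\[ F\Big(\coprod_{\Gamma/H}\cA\Big)=F(\ind\res\cA)\simeq N^H_E(\res\cA)\simeq0. \]
By (L4), Proposition~\ref{homology} and induction over skeleta, $F_c[E\times\II^k]\simeq0$. So $h(F)\simeq0$.

Next take $F'=\Sigma^nM_W$, with $n\in\mathbb{Z}$. It is built by colimits and shifts from functors $M_{\Gamma/H}$ for which $E$ is $H$-contractible. By Proposition~\ref{homology}(ii), the projection $\pi$ is an equivalence for $F'$. By Step~3, so is $r_{F'}$.

Let $\theta:F\to F'$ be any map. Proposition~\ref{homology}(iii) identifies the induced map $F_c[\II^k]\to F'_c[\II^k]$ with $\Sigma^{k+1}\theta$. Then
\[ r_{F'}\circ\Sigma^{k+1}\theta\simeq h(\theta)\circ r_F\simeq0, \]
so $\theta$ is null. As $n$ is arbitrary, $\map(N_E,M_W)\simeq0$.
\end{proof}

\subsection{Compactifications}\label{compact}

\begin{prop}\label{compactprop}
If $\Gamma$ is compactifiable, then some colored model $E$ for $E\Gamma(\ff)$ has an asymptotic contraction.
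\end{prop}

\begin{proof}
Let $\cE\subset X$ be as in the introduction. By equivariant simplicial approximation there is a cocompact colored complex $E$ with mutually inverse $\Gamma$-homotopy equivalences $a:E\to\cE$ and $b:\cE\to E$. Put $\kappa=ba$. The complex $E$ is locally finite and $b$ is proper. So $b$ induces continuous maps $e_\sigma:X\to\st(\sigma)^+$ that send $X-\cE$ to the base point. Note that $Z_\sigma=\Sigma^k\st(\sigma)^+$.

Let $\mathcal{M}(X)$ be the spectrum whose $k$-th space consists of the families of maps $X\times\sigma\to\Sigma^k\st(\sigma)^+$ that are $\Gamma$-equivariant and compatible with faces and collapses. Such a family is constructed one orbit of simplices at a time. Each step is a pullback of the fibration
\[ \Map^{\Gamma_\sigma}(X\times\sigma,\Sigma^k\st(\sigma)^+)\longrightarrow\Map^{\Gamma_\sigma}(X\times\partial\sigma,\Sigma^k\st(\sigma)^+). \]
There are finitely many steps, so Lemma~\ref{acyclic} shows that $\mathcal{M}(\bullet)\to\mathcal{M}(X)$ is a stable equivalence. The $e_\sigma$ form a point in the zeroth space of $\mathcal{M}(X)$. For some $k$, its image in $\Omega^k\mathcal{M}(X)_k$ can therefore be joined by a path to a point of $\Omega^k\mathcal{M}(\bullet)_k$. This path is an equivariant compatible family of continuous maps
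\[ c_\sigma:X\times I\times\sigma\times I^k\longrightarrow Z_\sigma. \]
They equal $*$ on $\partial I^k$, they satisfy $c_\sigma(\xi,0,y,w)=e_\sigma(\xi)\wedge w$, and $c_\sigma(\xi,1,y,w)$ is independent of $\xi$.

Let $\rho$ be the path metric on $E$, choose $x_0\in E$, and define
\begin{align*}
\lambda_t(y)&=\min\{1,\max\{0,2-\rho(y,x_0)/t\}\},\\
f^t_\sigma(x,u,y,w)&=c_\sigma\big(ax,\ u\lambda_t(y^\sigma),\ y^\sigma,\ w\big).
\end{align*}
Condition (C1) and the first half of (C2) are immediate. Condition (C3) holds because $\lambda_t$ has compact support, and $f^t_\sigma(p)=[\kappa x,w]$ wherever $\lambda_t$ vanishes.

Let $K\subset E$ be a finite subcomplex. For any open cover of $X$, all but finitely many translates of $aK$ lie in a member of the cover. To see this, apply the second condition on $X$ at each point of $X-\cE$. The neighborhoods so obtained cover $X$ except for a compact subset of $\cE$, and that subset meets only finitely many translates. Now the $c_\sigma$ are translates of finitely many maps with compact domain. We conclude that they are uniformly equicontinuous in their last three variables, and that
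\begin{itemize}
\item[($*$)] for each $\varepsilon>0$ and all but finitely many $\sigma$, the value $c_\sigma(ax,u,y,w)$ varies by less than $\varepsilon$ as $x$ ranges over $K$ with $u,y,w$ fixed.
\end{itemize}
By ($*$), the $c_\sigma$ are also uniformly equicontinuous in $x\in K$. For fixed $g$, the difference $\lambda_{t'}(gy')-\lambda_t(y)$ tends to $0$ uniformly as $t\to\infty$, provided that $|t-t'|$ and $\rho(y,y')$ stay bounded. Together with the equivariance of the $c_\sigma$, this gives (C4).

Finally, let $u=1$. For large $t$ we have $\lambda_t=1$ on the finitely many exceptional simplices in ($*$), and for those $f^t_\sigma$ is independent of $x$. For the others it varies by less than $\varepsilon$ on $K$. This is the asymptotic form of the second half of (C2).
\end{proof}

\subsection{CAT(0) Complexes}\label{cat}

Let $\Gamma$ act on a CAT(0) complex $E$ with metric $\rho$. After barycentric subdivision, $E$ is colored. The metric $\rho$ is complete~\cite[Chapter I.7]{bh}. The fixed sets are convex subcomplexes, hence empty or contractible, and they are nonempty for finite subgroups~\cite[Chapter II.2]{bh}. Since there are finitely many shapes, the diameters of the simplices are bounded by some $D$.

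The metrics $\rho$ and $d$ are uniformly equivalent. In one direction, barycentric coordinates are uniformly Lipschitz on simplices and $\rho$ is a path metric. In the other, two $d$-close points are both close to their normalized coordinatewise minimum, which shares a simplex with each.

We use three facts about complete CAT(0) spaces; see~\cite{sturm}. First, if $c$ is the point a fraction $s$ of the way from $a$ to $b$, then
\begin{equation}\label{cn}
\rho(z,c)^2\le(1-s)\rho(z,a)^2+s\rho(z,b)^2-s(1-s)\rho(a,b)^2 .
\end{equation}
Second, any four points satisfy
\begin{equation}\label{quad}
\rho(z,b)^2+\rho(z',a)^2-\rho(z,a)^2-\rho(z',b)^2\le2\rho(z,z')\rho(a,b).
\end{equation}
Third, finitely supported probability measures have barycenters, which commute with isometries and are $1$-Lipschitz for the $L^1$ Wasserstein distance.

Assume for now that $\Gamma$ and $E$ are countable, and fix $x_0\in E$. If $E$ is not locally finite, its balls need not be compact. The following lemma makes up for this with maps that behave like a quasicentral approximate unit. Compactness refers to the metric topology.

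\begin{lem}\label{approx}
There are functions $R_t:E\to E$, for $t=1,2,\dots$, with these properties.
\begin{enumerate}
\item[(i)] The image of $R_t$ lies in a compact set. On each finite subcomplex, $R_t$ is the identity for large $t$.
\item[(ii)] Fix $g\in\Gamma$ and a bound on $|t-t'|$. As $t\to\infty$,
\[ \rho(R_{t'}y',gR_ty)\le\rho(y',gy)+o(1), \]
uniformly for $y$ and $y'$ within distance $2t^{1/4}$ of $x_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Exhaust $\Gamma$ by finite symmetric sets $S_1\subset S_2\subset\cdots$. Choose compact sets $C_1\subset C_2\subset\cdots$, with $x_0\in C_1$, such that each finite subcomplex lies in some $C_r$, and such that $C_{r+1}$ contains $S_rC_r$ and all geodesics between points of $C_r$. This is possible because geodesics depend continuously on their endpoints. Let $\ell_r(y)=\rho(y,C_r)$, and choose a point $\pi_r(y)\in C_r$ nearest to $y$. Define $R_t(y)$ to be the barycenter of the points $\pi_r(y)$, $t<r\le2t$, with equal weights. Property (i) is clear.

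For (ii), let $g\in S_t$ and $r>t$. Put $z=gy$, $a=g\pi_r(y)$ and $b=\pi_r(y')$. The geodesic from $a$ to $b$ lies in $C_{r+2}$. Since $g^{-1}C_{r-1}\subset C_r$, we have $\rho(z,a)\le\ell_{r-1}(z)$. Also $\rho(y',b)\le\ell_{r-1}(y')$. Write $\Delta_r=\ell_{r-1}^2-\ell_{r+2}^2$. For $0<s\le1/2$, inequality~\eqref{cn} gives
\begin{align*}
(1-s)\rho(a,b)^2&\le\rho(z,b)^2-\rho(z,a)^2+\Delta_r(z)/s,\\
(1-s)\rho(a,b)^2&\le\rho(y',a)^2-\rho(y',b)^2+\Delta_r(y')/s.
\end{align*}
Add these, apply~\eqref{quad}, and solve the resulting quadratic inequality to get
\[ \rho(a,b)\le(1+2s)\rho(z,y')+\sqrt{(\Delta_r(z)+\Delta_r(y'))/s}. \]
The sum of the $\Delta_r(z)$ over $r$ telescopes and is at most $3\rho(z,x_0)^2=O(t^{1/2})$. The same bound holds for $y'$. Take $s=t^{-1/3}$ and average over $t<r\le2t$. By the Cauchy--Schwarz inequality and the Lipschitz property of barycenters,
\[ \rho(R_ty',gR_ty)\le\rho(y',gy)+O(t^{-1/12}). \]
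Replacing $R_ty'$ by $R_{t'}y'$ moves a mass $O(1/t)$ through a distance $O(t^{1/4})$. This proves (ii).
\end{proof}

\begin{prop}\label{catprop}
Let any group $\Gamma$ act on a CAT(0) complex $E$. Then $E\perp_\Gamma W$ for every $\Gamma$-CW complex $W$ each of whose isotropy groups fixes a point of $E$.
\end{prop}

\begin{proof}
By Lemma~\ref{formal}(iii) we may assume that $\Gamma$ is countable. The geodesics between points of a countable subcomplex form a separable set, which involves only countably many vertices. Iterating this observation gives a nonempty countable invariant convex subcomplex $E'$. Nearest point projection shows that $E'$ has a fixed point for every subgroup that has one in $E$. So $E'\to E$ is a $\Gamma$-homotopy equivalence. The restricted metric has all the properties listed above, and we may assume that $E$ is countable. By Theorem~\ref{key}, it remains to construct an asymptotic contraction. We take $k=0$.

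Put $\eta=1/(2m+2)$. Let $\kappa(x)$ be the point whose barycentric coordinates are proportional to $\max\{x_v-\eta,0\}$. The map $\kappa$ is equivariant, Lipschitz for $d$, and linearly homotopic to the identity. It carries compact sets into finite subcomplexes, because only finitely many coordinates exceed $\eta$ on a compact subset of $\ell^1$. Moreover,
\begin{equation}\label{near}
y\in\sigma\ \text{ and }\ \kappa(x)\in\st(\sigma)\quad\Longrightarrow\quad\rho(x,y)\le D.
\end{equation}

Let $Q_t(y)$ be the point a fraction $t^{-1/5}$ of the way from $R_t(y)$ to $x_0$. Let $G_t(x,u,y)$ be the point reached by travelling from $Q_t(y)$ toward $x$ for a distance $(1-u)(D+1)$, stopping at $x$ if it is reached. Define
\[ f^t_\sigma(x,u,y)=\begin{cases}[\kappa\,G_t(x,u,y^\sigma)]&\text{if }\rho(y^\sigma,x_0)\le t^{1/4},\\ *&\text{otherwise.}\end{cases} \]
Condition (C1) is clear, and at $u=1$ the value is independent of $x$. For fixed $t$, $x$ and $u$, all the points $G_t(x,u,y)$ lie in one compact set, by Lemma~\ref{approx}(i). Their images under $\kappa$ lie in a finite subcomplex, which gives (C3).

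From now on, $x$ ranges over a finite subcomplex, $y$ is a point of $E$ with $\rho(y,x_0)\le2t^{1/4}$, and all estimates are uniform as $t\to\infty$. For large $t$ we have $R_tx=x$, so Lemma~\ref{approx}(ii) gives $\rho(R_ty,x)\le\rho(y,x)+o(1)$. By convexity of the metric,
\[ \rho(Q_ty,x)\le(1-t^{-1/5})\rho(y,x)+o(1). \]
Consequently, either $G_t(x,u,y)=x$, or
\begin{equation}\label{far}
\rho(y,x)\ \ge\ \rho(G_t(x,u,y),x)+t^{-1/5}\rho(y,x)+(1-u)(D+1)-o(1).
\end{equation}

Let $u=0$. In the case~\eqref{far}, both $x$ and $G_t(x,0,y)$ are at distance more than $D$ from $y$. By~\eqref{near}, $f^t_\sigma$ and $[\kappa x]$ then both equal $*$. The same is true when $y^\sigma$ lies outside the ball of radius $t^{1/4}$. So (C2) holds for large $t$.

For arbitrary $u$, suppose that $\rho(y,x_0)\ge\frac12t^{1/4}$. Then $t^{-1/5}\rho(y,x)\to\infty$. In either case, $G_t(x,u,y)$ is at distance more than $D$ from $y$ for large $t$. Thus $f^t_\sigma=*$ whenever $\rho(y^\sigma,x_0)\ge\frac12t^{1/4}$, and in checking (C4) we need only consider pairs of points at which $f$ is given by the first formula. There, Lemma~\ref{approx}(ii) and convexity give
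\[ \rho(Q_{t'}y',gQ_ty)\le\rho(y',gy)+o(1), \]
since $t^{-1/5}\rho(x_0,gx_0)$ and $|t^{-1/5}-t'^{-1/5}|\,t^{1/4}$ both tend to $0$. By convexity again, $G_t(x,u,y)$ is a uniformly Lipschitz function of $(Q_ty,x,u)$, and this function commutes with isometries. As $\kappa$ is equivariant and uniformly continuous, (C4) follows.
\end{proof}

Theorem~B follows from Proposition~\ref{catprop}, with $W=E$, and Lemma~\ref{formal}(i).

\subsection{The Proof}\label{proof}

Call a $\Gamma$-CW complex \emph{proper} if its isotropy groups are finite. Call a group $\Gamma$ \emph{good} if $EH(\ff)\perp_HW$ for every subgroup $H\le\Gamma$ and every proper $H$-CW complex $W$. Finite groups are good. Subgroups of good groups are good, and so are directed unions of good groups, by Lemma~\ref{formal}(iii). For a good group the map~\eqref{assembly} has a left inverse natural in $\cA$, by Lemma~\ref{formal}(i).

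\begin{lem}\label{reduction}
Let $Y$ be a $\Gamma$-CW complex with good isotropy groups, such that $Y^K$ is contractible for all finite $K$. Suppose that $Y\perp_HW$ for every $H\le\Gamma$ and every proper $H$-CW complex $W$. Then $\Gamma$ is good.
\end{lem}

\begin{proof}
Lemma~\ref{formal}(ii) gives $EH(\ff)\times Y\perp_HW$. This product is again a model for $EH(\ff)$.
\end{proof}

Call a homomorphism $p:\Gamma\to Q$ \emph{admissible} if $p^{-1}(K)$ is good for every finite $K\le Q$. Define $\fS$ to be the class of groups $Q$ such that the domain of every admissible homomorphism to $Q$ is good. The identity map is admissible, so the groups in $\fS$ are good. Every finite group belongs to $\fS$.

\begin{proof}[Proof of Theorem A, parts (1)--(4)]
In each part, let $Q$ be the group in question and let $p:\Gamma\to Q$ be admissible. We must show that $\Gamma$ is good. Note that $p^{-1}(Q_0)$ is good whenever $Q_0\le Q$ belongs to $\fS$.

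(1) Let $E$ be the $Q$-complex given by Proposition~\ref{compactprop}. Each subgroup of $\Gamma$ acts on $E$ through $p$. The asymptotic contraction for $Q$ is also one for this action, and the fixed sets are still empty or contractible. The isotropy groups are good, because $p$ is admissible. Apply Theorem~\ref{key} and Lemma~\ref{reduction}.

(2) The group $\Gamma$ acts on the CAT(0) complex through $p$, with good isotropy groups. Apply Proposition~\ref{catprop} and Lemma~\ref{reduction}.

(3) An admissible map to a subgroup is admissible as a map to the larger group, so $\fS$ is closed under subgroups. If $Q$ is a directed union of groups $Q_i\in\fS$, then $\Gamma$ is the directed union of the good groups $p^{-1}(Q_i)$. In the last statement, $p^{-1}(q^{-1}(K))$ is good for each finite $K\le Q'$. So $qp$ is admissible, and $\Gamma$ is good because $Q'\in\fS$.

(4) A virtually cyclic group acts properly on a point or on a line, so it is in $\fS$ by (2). Let $Y$ be the universal space of $Q$ for the family of virtually cyclic subgroups. As a $\Gamma$-complex it has good isotropy groups. The Farrell--Jones conjecture with coefficients for $Q$ implies that $M^H_Y\to M^H_\bullet$ is an equivalence for every group $H$ mapping to $Q$~\cite[Sections 4 and 5]{br}. Thus $N^H_Y\simeq0$ for all $H\le\Gamma$, and Lemma~\ref{reduction} applies.
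\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Lemma~\ref{formal}(ii) with $Y=W=E\Gamma(\ff)$ and $Y'=E\Gamma(\mathcal{F})$. Since $Y\times Y'\simeq W$, the cofiber $C$ of $M_W\to M_{Y'}$ satisfies $\map(C,M_W)\simeq0$. So the identity of $M_W$ extends over $M_{Y'}$.
\end{proof}

\subsection{Elementary Amenable Groups and Linear Groups}\label{linear}

It remains to prove part (5). First note that $\fS$ is closed under finite products. Indeed, if $Q_1,Q_2\in\fS$ and $K\le Q_1$ is finite, then (3) applies to $K\times Q_2\to Q_2$, and then to $Q_1\times Q_2\to Q_1$. Also, a finitely generated virtually abelian group acts properly and cocompactly on a Euclidean space, preserving the Voronoi tessellation of an orbit. It is therefore in $\fS$, by (2).

\begin{lem}\label{amenable}
Every elementary amenable group belongs to $\fS$.
\end{lem}

\begin{proof}
Let $\fS'$ be the class of groups $N$ with the following property: every group having a finite index subgroup that embeds in $N$ belongs to $\fS$. Then $\fS'\subset\fS$, and $\fS'$ contains the trivial group. By~\cite[Lemma 3.1]{klm}, the elementary amenable groups are generated from the trivial group by directed unions and by extensions with finitely generated virtually abelian quotient. So it suffices to show that $\fS'$ is closed under these two operations.

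For directed unions, use (3) and the fact that a finite index subgroup of a finitely generated group is finitely generated.

For extensions, let $N\in\fS'$ be normal in $N_1$, with $N_1/N$ finitely generated and virtually abelian. Let $G$ have a finite index subgroup $G_0$ that embeds in $N_1$. We may assume that $G_0$ is normal in $G$. The subgroup $G_0\cap N$ has finitely many conjugates in $G$; let $L$ be their intersection. Then $G_0/L$ embeds in a finite power of $N_1/N$. So $G/L$ is finitely generated and virtually abelian, and it lies in $\fS$. The preimage in $G$ of a finite subgroup of $G/L$ contains $L\le N$ with finite index, so it lies in $\fS$ too. By (3), $G\in\fS$.
\end{proof}

In particular, by (3), a group belongs to $\fS$ if it maps to a group in $\fS$ with virtually solvable kernel. The use of buildings below follows Alperin and Shalen~\cite{as}.

\begin{lem}\label{algebraic}
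Let $K$ be a field with prime field $k$. If all eigenvalues of all elements of $H\le GL_n(K)$ are algebraic over $k$, then $H\in\fS$.
\end{lem}

\begin{proof}
The group $GL_r(\bar k)$ is in $\fS$ for every $r$. In positive characteristic it is locally finite. In characteristic zero it is a directed union of general linear groups over number fields, and each of these embeds in some $GL_{r'}(\mathbb{Q})$. R\"uping~\cite{rueping} proved the Farrell--Jones conjecture with coefficients for $GL_{r'}(\mathbb{Q})$, in both $K$- and $L$-theory, so (4) applies.

Choose a composition series of the $H$-module $\bar K^n$. The subgroup acting trivially on all the composition factors is nilpotent. So it suffices to treat the image $H'\le GL_r(\bar K)$ of $H$ on a single factor. This group is irreducible and its traces lie in $\bar k$. By Burnside's theorem, it contains a basis $h_1,\dots,h_{r^2}$ of the matrix algebra. The matrix $(\operatorname{tr}h_ih_j)$ is invertible and has entries in $\bar k$. Hence every element of $H'$ is a $\bar k$-linear combination of the $h_i$. Left multiplication on their $\bar k$-span embeds $H'$ in $GL_{r^2}(\bar k)$.
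\end{proof}

\begin{proof}[Proof of Theorem A, part (5)]
Elementary amenable groups were treated in Lemma~\ref{amenable}. Since $GL_n(A)$ embeds in $SL_{n+1}(A)$, it is enough to consider the groups $SL_n(A)$. By taking directed unions, we may assume that $A$ is a finitely generated ring. It then has finitely many minimal primes $\mathfrak{p}_j$, and its nilradical is nilpotent. So $SL_n(A)\to\prod_jSL_n(A/\mathfrak{p}_j)$ has nilpotent kernel, and we may assume that $A$ is a domain. Let $K$ be its field of fractions and $k$ the prime field.

Let $V$ be the normalization of a projective closure of the affine $k$-variety $\operatorname{Spec}(kA)$. Let $v_1,\dots,v_s$ be the discrete valuations of $K$ given by the finitely many prime divisors of $V$ at infinity. An element $a\in A$ with $v_i(a)\ge0$ for all $i$ has no poles on the normal projective variety $V$. It is therefore algebraic over $k$.

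For each $i$, the homothety classes of lattices in $K^n$ over the valuation ring of $v_i$ are the vertices of a Euclidean building, which is a CAT(0) complex~\cite[Sections 6.9 and 11.2]{ab}. The group $SL_n(A)$ acts on the product of these $s$ buildings, which is again a CAT(0) complex. The action on each factor preserves types. So the stabilizer $H$ of a cell fixes a vertex in each factor. As its elements have determinant $1$, it preserves a lattice for each $v_i$.

It follows that the characteristic polynomial of any element of $H$ has coefficients in $A$ on which every $v_i$ is nonnegative. These coefficients are algebraic over $k$, and hence so are the eigenvalues. By Lemma~\ref{algebraic}, $H\in\fS$. By (2), $SL_n(A)\in\fS$.

Finally, the adjoint representation of a Lie group with finitely many components has virtually abelian kernel. So such a group, regarded as a discrete group, belongs to $\fS$, and so do its subgroups.
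\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} P.~Abramenko and K.~S.~Brown, \emph{Buildings: Theory and Applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem{as} R.~C.~Alperin and P.~B.~Shalen, \emph{Linear groups of finite cohomological dimension}, Invent. Math. 66 (1982), 89--98.

\bibitem{bartels} A.~Bartels, \emph{On the domain of the assembly map in algebraic $K$-theory}, Algebr. Geom. Topol. 3 (2003), 1037--1050.

\bibitem{bfjr} A.~Bartels, F.~T.~Farrell, L.~E.~Jones and H.~Reich, \emph{On the isomorphism conjecture in algebraic $K$-theory}, Topology 43 (2004), 157--213.

\bibitem{bl} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012), 631--689.

\bibitem{br} A.~Bartels and H.~Reich, \emph{Coefficients for the Farrell--Jones conjecture}, Adv. Math. 209 (2007), 337--362.

\bibitem{bro} A.~Bartels and D.~Rosenthal, \emph{On the $K$-theory of groups with finite asymptotic dimension}, J. Reine Angew. Math. 612 (2007), 35--57.

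\bibitem{bh} M.~R.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-positive Curvature}, Springer, 1999.

\bibitem{bekw} U.~Bunke, A.~Engel, D.~Kasprowski and C.~Winges, \emph{Injectivity results for coarse homology theories}, arXiv:1809.11079.

\bibitem{cappell} S.~E.~Cappell, \emph{Unitary nilpotent groups and Hermitian $K$-theory. I}, Bull. Amer. Math. Soc. 80 (1974), 1117--1122.

\bibitem{cp} G.~Carlsson and E.~K.~Pedersen, \emph{Controlled algebra and the Novikov conjectures for $K$- and $L$-theory}, Topology 34 (1995), 731--758.

\bibitem{cgm} A.~Connes, M.~Gromov and H.~Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. 3 (1993), 1--78.

\bibitem{dl} J.~F.~Davis and W.~L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory}, $K$-Theory 15 (1998), 201--252.

\bibitem{ghw} E.~Guentner, N.~Higson and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005), 243--268.

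\bibitem{hp} I.~Hambleton and E.~K.~Pedersen, \emph{Identifying assembly maps in $K$- and $L$-theory}, Math. Ann. 328 (2004), 27--57.

\bibitem{kasparov} G.~G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{ks} G.~G.~Kasparov and G.~Skandalis, \emph{Groups acting on buildings, operator $K$-theory, and Novikov's conjecture}, $K$-Theory 4 (1991), 303--337.

\bibitem{kasfdc} D.~Kasprowski, \emph{On the $K$-theory of groups with finite decomposition complexity}, arXiv:1304.4263.

\bibitem{kaslie} D.~Kasprowski, \emph{On the $K$-theory of subgroups of virtually connected Lie groups}, arXiv:1409.3452.

\bibitem{kaslin} D.~Kasprowski, \emph{On the $K$-theory of linear groups}, arXiv:1502.02240.

\bibitem{klm} P.~H.~Kropholler, P.~A.~Linnell and J.~A.~Moody, \emph{Applications of a new $K$-theoretic theorem to soluble group rings}, Proc. Amer. Math. Soc. 104 (1988), 675--684.

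\bibitem{ls} W.~L\"uck and W.~Steimle, \emph{Splitting the relative assembly map, Nil-terms and involutions}, arXiv:1501.02602.

\bibitem{mn} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{rty} D.~A.~Ramras, R.~Tessera and G.~Yu, \emph{Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory}, arXiv:1111.7022.

\bibitem{ros} D.~Rosenthal, \emph{Continuous control and the algebraic $L$-theory assembly map}, arXiv:math/0312046.

\bibitem{rueping} H.~R\"uping, \emph{The Farrell--Jones conjecture for $S$-arithmetic groups}, J. Topol. 9 (2016), 51--90.

\bibitem{sturm} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.

\bibitem{wald} F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978), 135--256.

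\bibitem{wegner} C.~Wegner, \emph{The Farrell--Jones conjecture for virtually solvable groups}, J. Topol. 8 (2015), 975--1016.

\end{thebibliography}

\end{document}
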